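# Isoperimetric Tilings of Normed Planes

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the Honeycomb Conjecture in every normed plane, with no convexity assumption on the tiles. For any norm, a least-perimeter unit-area tiling is given by translates of a single hexagon, similar to the smallest hexagon circumscribed about the Wulff shape.

## 1. Introduction

L. Fejes Tóth [F] showed that regular hexagons have the least perimeter among unit-area tilings by convex polygons, and in 2001 Hales [H1] removed the convexity hypothesis. Both theorems concern Euclidean length. In a crystal the cost of an interface depends on its direction, so that length is measured by a norm (see [MFG]). The best single cell is then the *Wulff shape* $W$, which usually does not tile. What is the best tiling? Our main Theorem 4.4 answers this for all norms:

*Let $A_6$ be the least area of a hexagon circumscribed about $W$. Every tiling by unit-area regions has at least $\sqrt{A_6}$ of boundary per unit area, and translates of one hexagon attain this bound.*

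The tiles may be curved, nonconvex or disconnected, and the norm need not be smooth or strictly convex. The proof does not use Hales's theorem, which it includes as a special case.

The closest earlier work is by Lángi and Wang [LW], who asked the question for normal tilings by convex tiles. For those tilings they proved that hexagons minimize the mean *squared* perimeter. They obtained the mean perimeter for norms satisfying a Dowker-type condition, which fails for the regular octagon, decagon and 14-gon. Cesaroni and Novaga [CN] treated lattice tilings by a single tile. Without convexity or periodicity, we know of no earlier results beyond what follows directly from Hales's theorem or from a Wulff shape that tiles.

Our starting point is the method of Chung et al. [C] for pentagons: bound each tile by a circumscribed polygon, linearize, and sum using Euler's formula. Here the linearization leaves second-order errors of the wrong sign, and for some norms an edge can bend almost for free. We pay for these errors with pressure. If the theorem fails, a network minimizing a suitable energy is an equilibrium foam. Its reciprocal figure yields a global inequality containing the squares of the pressures (Proposition 3.3). A cell with other than six sides forces a pressure difference, which provides the needed gain. The energy is designed to cap the pressure of elongated cells, and this controls the nearly free edges. The proof then reduces to one elementary inequality per edge (Lemma 4.3).

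*Sources.* Truncating the area, and crediting the bulge of an edge to one side while debiting the other, are ideas of Hales [H1]. Reciprocal figures of foams appear in Moukarzel [Mo]. The existence argument is modeled on Morgan's [M]. The measure $\Phi$ below is a calibration of the kind used in Aubry–Mather theory, the measure $m$ is an angle in the sense of Brass [B], and moving inscribed hexagons by traceless matrices comes from work on Reinhardt's conjecture [H2].

## 2. Tilings and Wulff Shapes

**2.1. Definitions.** Lengths are measured in a fixed norm $\|\cdot\|$. We write $|E|$ for area and $\wedge$ for the determinant. The *Wulff shape* is the centrally symmetric convex body $W$ with
$$\|v\|=\max_{\xi\in W}\xi\wedge v .$$
Let $|\cdot|_W$ be the norm with unit ball $W$, and let $A_n$ be the least area of an $n$-gon containing $W$. By Dowker [D], the sequence $A_n$ is convex, and $A_6$ is attained by a centrally symmetric hexagon $H$ (possibly a parallelogram).

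A *network* is a finite plane graph with rectifiable edges. Its faces are indexed by $i$, with $i=0$ for the exterior. A bounded face has area $a_i$, and we put $\bar a_i=\min(a_i,1)$. Let $\ell_i$ be *half* the perimeter of face $i$, so that the total length is $L=\sum_{i\ge0}\ell_i$.

A *tiling* is given by a locally finite graph with rectifiable edges, each tile being a union of faces. Its *perimeter ratio* is the lower limit, as $R\to\infty$, of the length of the graph in the disc of radius $R$ divided by $\pi R^2$.

**2.2. The Wulff inequality.** For a convex body $K$ and a closed curve $P$ enclosing algebraic area $a\ge 0$,
$$\oint\max_{\xi\in K}\xi\wedge dP\ \ge\ 2\sqrt{|K|\,a}.\tag{1}$$
For curves that are not simple, apply the classical inequality to each superlevel set of the winding number.

The perimeter of a polygon circumscribed about $W$ is twice its area. So the unit-area copy of $H$ has perimeter $2\sqrt{A_6}$, and its translates tile with perimeter ratio $\sqrt{A_6}$.

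**2.3. Irreducible shapes.** A *triple* consists of points $\xi_1,\xi_2,\xi_3\in\partial W$ with sum $0$ and $\xi_1\wedge\xi_2>0$. We use three published facts.

* The least value of $\xi_1\wedge\xi_2$ is $A_6/4$ (Reinhardt [R]). Triples attaining it are called *critical*.
* $W$ contains an *irreducible* centrally symmetric convex body with the same $A_6$. Unless it is a parallelogram, such a body has $C^1$ boundary, and each boundary point lies in exactly one critical triple, which moves continuously and monotonically with the point (Mahler [Ma1, Thm. 1, Lemmas 6, 9], [Ma2, Thm. 3]; see [KRS, §§1–2]).
* Always $|W|\ge0.8926\,A_6$ (Tammela [T]).

Shrinking $W$ shortens every curve, so we may assume that $W$ is irreducible. Scale the norm so that $A_6=4$, and put $B=W/2$ and $\delta=|B|\le1$. Our goal is $L\ge2\sum\bar a_i$. By (1), every face has
$$\ell^2\ge4\delta a.\tag{2}$$
This settles the case $\delta=1$, so from now on $0.8926\le\delta<1$.

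A *step* is the counterclockwise arc of $\partial W$ from $\xi_1$ to $-\xi_3$ for a critical triple. Six consecutive steps make up $\partial W$. For an arc $I$, put $\mu(I)=\int_I\xi\wedge d\xi$. The whole boundary has $\mu=8\delta$, and a step has $\mu\ge1$. If the tangent turns through less than $\pi$ along $I$, let $\operatorname{cap}(I)$ be the area between the arc $I/2$ of $\partial B$ and its two end tangents.

**Lemma 2.4.** *There are a number $0<\sigma<0.09$ and centrally symmetric measures $\Phi$ and $m$ on $\partial W$ with the following properties. Put*
$$\theta=\frac{10\sigma}{1+6\sigma}<0.585,\qquad \zeta=\frac1{32\sigma}-\frac1{16},\qquad \beta=\begin{cases}0.083&\text{if }\theta\le1/4,\\ 0.1001&\text{if }\theta>1/4.\end{cases}$$

*(a) Let $I$ be an arc from $\xi$ to $\xi'$, at most half of $\partial W$. Then $\mu(I)\ge|\xi'-\xi|_W$, and $I$ lies within a step if and only if $|\xi'-\xi|_W\le1$.*

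*(b) $\Phi(\partial W)=1-\delta+6\sigma$, and $\operatorname{cap}(I)\ge\Phi(I)-\sigma$. The measure $\Phi$ is absolutely continuous with respect to the tangent angle.*

*(c) Every arc has $\Phi(I)\le\zeta\mu(I)$ and $\Phi(I)\le\sigma+0.13\,\mu(I)$.*

*(d) Every step has $m=1$, and $\sigma m\le\beta\mu$.*

*Proof.* Move the critical triple, taking as parameter $t$ the total $\mu$-measure swept out by its three points. Since $\sum\xi_j=0$ and $\xi_1\wedge\xi_2=1$, the velocities $v_j$ satisfy almost everywhere
$$v_1=\alpha_2\xi_2-\alpha_3\xi_3,\qquad \xi_1\wedge v_1=\alpha_2+\alpha_3,\qquad v_1\wedge v_2=D:=\alpha_1\alpha_2+\alpha_2\alpha_3+\alpha_3\alpha_1,$$
and cyclically. Here $\sum\alpha_j=1/2$, and $\alpha_j\ge0$ by convexity.

The tangent at $\xi_j$ is never parallel to another $\xi_k$. Otherwise the tangents at $\pm\xi_j,\pm\xi_k$ would bound a parallelogram of area $4$, and Dowker's theorem would give $\delta=1$. The ratios of the $\alpha_j$ are determined by the tangent directions, so the $\alpha_j$ are positive, continuous and of bounded variation. Differentiating gives $v_1\wedge dv_1=\alpha_3\,d\alpha_2-\alpha_2\,d\alpha_3+D(\alpha_2+\alpha_3)\,dt$. Hence
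$$\textstyle\sum_j\alpha_j\,v_j\wedge dv_j=2D^2\,dt,\tag{3}$$
and each term is a nonnegative measure. The tangents at the six points $\pm\xi_j$ bound a hexagon of area $4$, whose side through $\xi_j$ has endpoints $\xi_j\pm(\alpha_j/D)v_j$. In particular $\xi_j$ is the midpoint of that side.

(a) As in any normed plane, $|\xi'-\xi|_W$ is nondecreasing as $\xi'$ runs from $\xi$ to $-\xi$. At the end of the step it equals $1$, and it has positive derivative there because $D>0$. Also, every point of $\partial W$ has determinant $1$ with another, so $\|v\|\ge|v|_W$. Thus $\mu(I)$, which is the length of $I$, is at least $|\xi'-\xi|_W$.

(b) Let $\phi$ be the tangent angle, and let $b_0$ be the Euclidean half-length of the side of the corresponding hexagon about $B$. Define
$$d\Phi=\tfrac12b_0^2\,d\phi=\frac{\alpha_j^2}{8D^2}\,v_j\wedge dv_j\quad\text{at }\xi_j.$$
When an endpoint of $I$ moves outward, $\operatorname{cap}(I)$ grows by $\frac12b^2\,|d\phi|$, where $b$ is the length of the tangent segment at that end. For a step, $b=b_0$ at both ends. So $\operatorname{cap}-\Phi$ has the same value $-\sigma$ on all steps. For shorter arcs $b\le b_0$, and for longer arcs $b\ge b_0$, so this value is the minimum. The six caps of a hexagon add up to $1-\delta$, which gives the total mass.

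It follows that every $n$-gon circumscribed about $B$ has area at least $1+\sigma(6-n)$. Since $\delta<1$, we have $\sigma>0$.

(c), (d) Suppose that $\alpha_1\ge\alpha_2\ge\alpha_3$ at a given time, and put $y=\alpha_1/(\alpha_2+\alpha_3)$. The tangents at $\pm\xi_1,\pm\xi_2$ bound a parallelogram of area $4(1+\alpha_3^2/D)$. Therefore $\alpha_3^2\ge2\sigma D\ge2\sigma(4y+1)\alpha_3^2$, that is, $y\le4\zeta$. By (3), $d\Phi\le\alpha_j\,dt/4$ at $\xi_j$. This proves $\Phi\le\zeta\mu$.

Let $\rho=\min_j\xi_j\wedge v_j=1/(2+2y)\ge4\sigma/(1+6\sigma)$. The triple advances one step in time $4\delta$. Let $\mu_0$ be the integral of $\rho$ over this time, and put $dm=\rho\,dt/\mu_0$ at each of the six points. Then steps have $m=1$, and
$$m\le\mu/\mu_0,\qquad \mu_0\ge16\delta\sigma/(1+6\sigma).$$
By (3) again, the three values of $d\Phi$ sum to at most $\frac14\max\alpha_j\,dt=\frac14(\frac12-\rho)\,dt$. Hence $1-\delta+6\sigma\le\delta-\mu_0/2$, and so
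$$(1+6\sigma)^2\le2\delta(1+2\sigma).\tag{4}$$
This gives $\sigma<0.09$. Since $1+6\sigma=1/(1-0.6\theta)$, it also gives
$$\frac{\sigma}{\mu_0}\le\frac{1+6\sigma}{16\delta}\le\min\Big\{\frac1{16(0.8926)(1-0.6\theta)},\ \frac{1-0.4\theta}8\Big\}\le\beta,$$
where we use the first bound for $\theta\le1/2$ and the second for $\theta\ge1/2$.

For the remaining inequality in (c), cut $I$ into full steps and a remainder. The cap of a step is at most $(1-\delta)/2$, so a step has $\Phi\le\sigma+(1-\delta)/2\le0.13$. Here we used $\delta\ge0.8926$ for $\sigma\le0.076$, while (4) gives $\delta\ge0.92$ for larger $\sigma$. If the remainder runs from $\xi$ to $\xi'$, then $|\xi'-\xi|_W\le1$. Its end tangents therefore meet at a point $c\xi+c'\xi'$ with $0\le c,c'\le1$. Hence its cap is at most $\mu/8$, and (b) finishes the proof. ∎

## 3. Equilibrium Networks

**3.1. Definitions.** Put $\psi(s)=\min(s,1)$. Give each bounded face the *credit*
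$$G=(1+\theta)\bar a+(1-\theta)\max\{\bar a,\psi(\ell/2)\}.$$
The credit is nondecreasing and subadditive in $(a,\ell)$, has slope at most $1/2$ in $\ell$, and satisfies $2\bar a\le G\le\max(2\bar a,\ell)$. Put
$$\mathcal E=L-\sum G_i,\qquad U=\sum\bar a_i,\qquad \mathcal F=\mathcal E+\Pi(U).$$
Here $\eta>0$ is small, and $\Pi$ is the $C^1$ function that equals $\eta U^2$ until its slope reaches $1/2$ and is linear afterward. Cutting a region into several faces increases $\sum G_i$ by more than it increases $\Pi(U)$. So in comparison arguments we may treat a disconnected region as one face.

To find minimizers we smooth the problem. For small $\nu>0$, replace $W$ by a smooth symmetric body of positive curvature within distance $\nu$. Replace $\psi$ by a smaller concave $C^1$ function that agrees with it outside $(1-\nu,1+\nu)$.

**Lemma 3.2.** *In the smoothed problem, suppose that $\inf\mathcal F<0$. Then the infimum is attained by a connected network with trivalent vertices, whose bounded faces are Jordan domains. Its length and number of edges are bounded independently of $\nu$, it has $\eta U<0.12$, and each face with $G<\ell$ has at least three edges.*

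*Proof. Step 1: bounds.* By (2), $\ell-G\ge-0.12\,\bar a$. So $\mathcal F<0$ implies $\eta U<0.12$. Since $G\le2\bar a+\ell/2$, it also implies $L\le4U$.

Call a bounded face *small* if $\ell\le1/2$. By (2), faces with $\ell\le 1$ have $G=(1+\theta)a+(1-\theta)\ell/2<\ell$. Each of the following deletions lowers $\mathcal F$:

* an edge with the same face on both sides;
* the common boundary of two small faces;
* for a face with $G<\ell$ and at most two neighbors, the longer of its boundaries with a neighbor.

In the last case we save a length $L'\ge\ell$ and lose a credit of at most $G+(L'-\ell)/2<L'$. After all such deletions, every small face has at least three distinct neighbors, none of them small. By planarity the number of faces is bounded in terms of $L$. So is the number of edges, once vertices of degree two are suppressed.

*Step 2: cones.* Consider $k\ge4$ radii of a norm ball of radius $r$, in cyclic order, with coincidences allowed. Give the sectors weights $\tau_j\in[1/2,1]$, and weight each radius by the mean of the two adjacent weights. We claim that the weighted length can be lowered by $c_kr$, with $c_k>0$, while keeping the outer endpoints fixed.

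Each radius $v$ exerts a force equal to its weight times the point $\xi\in\partial W$ with $\xi\wedge v=\|v\|$. If the forces do not sum to zero, move the center. Otherwise they are the consecutive sides of a convex polygon with vertices $F_j$, one for each sector, where $|F_j-F_{j+1}|_W=(\tau_j+\tau_{j+1})/2$. Pull the two radii bounding sector $j$ a little way into that sector, and join their common endpoint to the center by a new edge. This gains to first order if
$$|F_{j-1}-F_{j+1}|_W>(\tau_{j-1}+\tau_{j+1})/2.$$
The inequality holds for a sector of angle $0$. If there is no such sector, the polygon is strictly convex. The diagonals of $F_1F_2F_3F_4$ then add up to more than $|F_1-F_2|_W+|F_3-F_4|_W$, so the inequality holds for $j=2$ or $j=3$. Compactness gives the uniform gain.

*Step 3: the limit.* Take a minimizing sequence $\Gamma_h$ reduced as in Step 1, with its components translated into a fixed ball. After passing to a subsequence, the graphs have one combinatorial type, the $a_i$ and $\ell_i$ converge, and the edges converge uniformly.

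For each face, choose the branch of the maximum in $G$ that is active in the limit. Let $\tau_i=1-\partial G/\partial\ell$ for that branch, and let $\tau_0=1$. Suppose that a modification inside a ball of radius $r$ changes lengths by $O(r)$. Then, as $h\to\infty$, it changes $\mathcal F$ by at most the change in $\sum\tau_i\ell_i$, plus $o(r)$.

Fix a point $P$. Replacing the part of $\Gamma_h$ in the ball of radius $r$ about $P$ by the bounding circle shows that this part has length $O(r)$. Let $N(r)$ be the lower limit, as $h\to\infty$, of the weighted number of points of $\Gamma_h$ on that circle. It takes values in a discrete set. By the coarea inequality and Fatou's lemma, $N$ has a finite essential lower limit $N_0$ as $r\to0$.

Choose a small generic $r$ such that $N(r)=N_0$ and $N\ge N_0$ almost everywhere on $(0,r)$. The weighted length in the ball is then at least $N_0r-o(1)$. Along a subsequence, $N_0r$ is the weighted length of the cone over the points on the circle. By Step 2 there are at most three such points.

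Thus at most three branches of the limit map leave $P$. Apart from components of the graph that collapse entirely, at least two branches leave each component of the preimage of $P$, because there are no bridges. So this preimage is connected, and the image is a network with vertices of degree three. It minimizes $\mathcal F$, since $\mathcal F$ increases with the length of each edge and collapsed faces have $\ell\ge G$.

If this minimizer were disconnected, sliding one component toward another would give a minimizing sequence with four branches at the limiting point of contact. It has no bridges, by Step 1, and it is not a single loop, since a loop has $\mathcal E\ge0$. The remaining claims follow from Step 1. ∎

Let $n_i$ be the number of edges of face $i$. Put $\chi_i=1$ for bounded faces and $\chi_0=-1$. Euler's formula gives
$$\textstyle\sum_{i\ge0}(6\chi_i-n_i)=0.\tag{5}$$

**Proposition 3.3.** *Suppose that some network has $L<2\sum\bar a_i$. Then for some $\eta>0$ there is a connected trivalent plane graph, mapped into the plane not necessarily injectively, with $\mathcal E+\eta U^2\le-2$. Its faces have weights $\tau_i=1-u_i$ and pressures $p_i=1+q_i$, where $p_0=2\eta U\le1/4$ and $p_0\le p_i\le2$, with the following properties.*

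*(i) Each face is either* full *or* starved. *The exterior is full, and full faces have $u=0$.*

* *A bounded full face has $G=2\bar a$. If $a<1$ then $q=1$; if $a>1$ then $p=p_0$; and if $q>\theta$ then $\ell\le2\bar a$.*
* *A starved face has $a\le\psi(\ell/2)$, $q=\theta$, $n\ge3$ and $0\le u\le(1-\theta)/2$. If $\ell>2$ then $u=0$, and if $\ell<2$ then $u=(1-\theta)/2$.*

*(ii) Orient an edge $e$ with face $i$ on its left and face $j$ on its right, and put $\tau_e=(\tau_i+\tau_j)/2$. Along $e$ there is a point $\xi\in\partial W$ with*
$$\xi\wedge dP=\|dP\|,\qquad \tau_e\,d\xi=(p_i-p_j)\,dP.$$
*For the three outgoing edges at a vertex, $\sum\tau_e\xi=0$. Around face $i$, the point $\xi$ winds $\chi_i$ times, crossing a counterclockwise* corner arc *of less than half a turn at each vertex.*

*(iii) Let $I_e$ be the arc that $\xi$ traces along $e$, and let $R_i=\sigma(6\chi_i-n_i)-\sum_{e}\pm\Phi(I_e)$. Here and below, a sum over the edges of a face takes the sign $+$ when that face has the higher pressure. Then*
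$$\sum_{i\ge1}\big(\tau_i^2-p_i\tau_i\ell_i+p_i^2\bar a_i\big)-1-p_0\ell_0-p_0^2U\ \le\ \sum_{i\ge1}(1-\tau_i^2)R_i.\tag{6}$$

*Proof.* Many distant copies of the given network have $\mathcal E<-3$. So $\inf\mathcal F<-2$ for some $\eta$ and all small $\nu$. Take the minimizer of Lemma 3.2.

Call a face starved if $\bar a<\psi(\ell/2)$; it then has $G<\ell$. Bound each credit below by a concave function that agrees with it at the minimizer. For starved faces, and for faces with $a\ge1$ and $\ell>2+2\nu$, use $(1+\theta)\bar a+(1-\theta)\psi(\ell/2)$. For all others use $2\bar a$. Let $c_i\in\{1+\theta,2\}$ be the coefficient of $\bar a_i$, and let $p_0=\Pi'(U)$.

The Lagrange multiplier rule provides numbers $p_i-p_0\in(c_i-p_0)\,\partial\psi(a_i)$, with $\psi$ unsmoothed here, such that
$$\textstyle\sum\tau_i\ell_i-\sum(p_i-p_0)a_i$$
is stationary. The first variation gives (ii). Letting $\nu\to0$ along a subsequence gives (i) and preserves (ii). Each edge converges to a segment or to a scaled arc of $\partial W$, and areas are now understood algebraically.

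We prove (6) by working with the smoothed minimizers and then passing to the limit. As $P$ runs around face $i$, let $K_i$ be the closed curve that follows $\xi/2$ along the edges and follows the two tangents to $B$ across each corner arc. Its algebraic area is $\chi_i\delta$ plus the caps of the corner arcs. By Lemma 2.4(b), this is at least $\chi_i+R_i$ in the limit. The closed curve $Y_i=\tau_iK_i-p_iP$ has algebraic area
$$\tau_i^2\operatorname{area}(K_i)-p_i\tau_i\ell_i+p_i^2a_i,\qquad\text{where }a_0=-\textstyle\sum_{i\ge1}a_i.$$

Along an edge, $Y_i-Y_j=\tau_e\xi-(p_i-p_j)P$ is constant, and these constants sum to zero around each vertex. Since the sphere is simply connected, we can translate the $Y_i$ so that they agree along every edge. In the sum of their areas the edges then cancel.

At each vertex there remains a closed path along three lines parallel to the three edges, taken in clockwise order. This path is a triangle of nonpositive algebraic area. Hence the areas of the $Y_i$ have nonpositive sum. Finally, $\sum R_i=0$ by (5), and $(p_i^2-p_0^2)a_i=(p_i^2-p_0^2)\bar a_i$ by (i). This gives (6). ∎

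## 4. Isoperimetric Tilings of Normed Planes

We study the equilibrium of Proposition 3.3. Put
$$\Theta=\theta+\theta^2/2<1,\qquad \lambda=\frac{\theta^2}{3\sigma}=\frac{\theta(10-6\theta)}3,\qquad \varepsilon=\begin{cases}0.24&\text{if }\theta\le1/4,\\0.04&\text{if }\theta>1/4.\end{cases}$$
For a full face put
$$\omega=(\Theta-q-q^2/2)_+,\qquad \hat\omega=\min(\omega,\lambda/1.175).$$
Both are nonincreasing in $q\in[-1,1]$ and vanish for $q\ge\theta$.

An edge $e$ has length $L_e$ and curvature $\kappa_e=|p_i-p_j|/\tau_e$, so that $\mu(I_e)=\kappa_eL_e$. Put $t_e=m(I_e)$, and let $s_e$ be the area between $e$ and its chord. Applying (2) to $e$ together with its point reflection gives $s_e\le L_e^2/7.14$.

Call $e$ *ordinary* if both its faces are full. Call it *hot* if it separates a starved face from a full face with $q>\theta$. For an ordinary edge put $z_e=\min(s_e,\Phi(I_e))$ if both faces have $q\le\theta$, and $z_e=0$ otherwise. By Lemma 2.4,
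$$\sigma t_e\le\beta\kappa_eL_e,\qquad z_e\le\zeta\kappa_eL_e,\qquad z_e\le\min\{L_e^2/7.14,\ \sigma+0.13\,\kappa_eL_e\}.\tag{7}$$
In particular $z_e\le L_e/2$: use the first term of the minimum if $L_e\le3$, and the second otherwise. Edges of length $0$ are omitted from sums with denominator $L_e$.

**Lemma 4.1.** *For a full face put $r_i=\sum_{e\text{ ordinary}}\pm t_e-(6\chi_i-n_i)$. Then $r_i\ge0$ when $q_i\le\theta$. If $N_*$ is the number of starved faces, then*
$$\sum_{q_i<\theta}r_i\le3N_*+\sum_{e\text{ hot}}t_e.$$
*A bounded full face with $q\le0$ has $n-6\le(6.2+3|q|)\,\ell$.*

*Proof.* Consider a corner arc from $\xi$ to $\xi'$ of a full face. Let $\tau,\tau'\in[1/2,1]$ be the weights of the other two faces at that vertex. By the balance of forces, $|(1+\tau')\xi'-(1+\tau)\xi|_W=\tau+\tau'$. The triangle inequality then gives $2/3\le|\xi'-\xi|_W\le1$. By Lemma 2.4, the corner arc has $m\le1$ and $\mu\ge2/3$.

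The corner arcs and the signed edge arcs of a face have total $m$-measure $6\chi_i$. So $r_i\ge-\sum\pm t_e$, summed over the edges of the face that are not ordinary. Only hot edges have the sign $+$ in this sum. This proves $r_i\ge 0$ for $q_i\le\theta$. By (5), the sum of all the $r_i$ equals the sum of $6-n$ over starved faces, which is at most $3N_*$. The displayed inequality follows.

If $q\le0$, every edge toward a higher pressure has $\kappa\le1+|q|$. (For a starved neighbor use $\tau_e\ge(3+\theta)/4$.) Adding $\mu$-measures gives $\frac23n\le8+2(1+|q|)\ell$. Finally, $\ell\ge1.889$ by (2). ∎

**Lemma 4.2.** *A bounded full face with $q<\theta$ satisfies*
$$\omega(\ell-2)\ \ge\sum_{e\text{ ordinary}}\Big[\pm(\hat\omega\sigma t_e-\omega z_e)-1.2\,\omega\frac{(\sigma t_e+z_e)^2}{L_e}\Big]-\lambda\sigma r-\frac\varepsilon2q^2\ell .$$
*The exterior satisfies the same inequality with $\omega\ell_0$ on the left.*

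*Proof.* The exterior has the lowest pressure, so all its signs are $-$. The claim for it follows from $\ell_0\ge\sum z_e$, $r\ge0$ and $\sum\pm t_e-r=-6-n<0$.

A bounded face with $q<\theta$ has $a\ge1$, and all its convex edges are ordinary. Keep the convex edges with $s_e>\Phi(I_e)$, and replace every other edge by its chord. The new curve is no longer than the old one. It encloses algebraic area at least
$$X=1-\sum_{\text{replaced, ordinary}}\pm z_e .$$
Let $K$ be the intersection of the supporting half-planes of $B$ whose directions occur on the new curve. It is the union of $B$ and at most $n$ caps. Put $w=\sigma(6-n)$ and $w^*=\max(w,\delta-1)$. By Lemma 2.4(b) and $|K|\ge\delta$,
$$|K|\ge Y:=1+w^*-\sum_{\text{kept}}z_e .$$
By (1), $\ell^2\ge4XY$ when $X$ and $Y$ are positive. If $X+Y>\ell$, it follows that $(X+Y)^2-\ell^2\le(X-Y)^2$. Hence in all cases
$$\ell-2\ \ge\ w^*-\sum\pm z_e-\frac{(X-Y)^2}{2\ell}.\tag{8}$$

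Let $w_-=\max(-w^*,0)\le1-\delta\le0.057\,\ell$, and let $b=\min(\sigma r,w_-)$. Since $w=\sigma\sum\pm t_e-\sigma r$, we have $|X-Y|\le\sum(\sigma t_e+z_e)+b$. Use $(c+b)^2\le1.2c^2+6b^2$, the Cauchy–Schwarz inequality and $\sum L_e\le2\ell$ to obtain
$$\frac{(X-Y)^2}{2\ell}\le1.2\sum\frac{(\sigma t_e+z_e)^2}{L_e}+0.175\,b.$$
Splitting $\omega$ as $\hat\omega+(\omega-\hat\omega)$ gives
$$\omega(w^*-0.175\,b)\ \ge\ \hat\omega\sigma\sum\pm t_e-\lambda\sigma r-1.175\,(\omega-\hat\omega)\,w_- .$$
It remains to show that the last term is at most $\frac\varepsilon2q^2\ell$ in absolute value.

Put $g=\lambda/1.175-\Theta\ge1.836\,\theta-2.203\,\theta^2>0$. Then $\omega=\hat\omega$ unless $q<0$, and in that case
$$\omega-\hat\omega=(|q|-q^2/2-g)_+\le q^2\Big(\frac1{4g}-\frac12\Big).$$

* If $\theta>1/4$, then $g\ge0.32$, and $w_-\le0.057\,\ell$ suffices.
* If $0.1\le\theta\le1/4$, then $g\ge0.16$, and the same bound suffices.
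* If $\theta\le0.1$, then $g\ge15.18\,\sigma$. Lemma 4.1 gives $(\omega-\hat\omega)w_-\le6.2\,\sigma\ell\,(|q|-g)_+\le6.2\,\sigma\ell q^2/(4g)$, which suffices. ∎

**Lemma 4.3.** *An ordinary edge between faces with $q_i\ge q_j$ satisfies*
$$\frac{1-\varepsilon}4(q_i^2+q_j^2)L_e+(\omega_j-\omega_i)(z_e-\sigma t_e)\ \ge\ 1.2\,(\omega_i+\omega_j)\frac{(\sigma t_e+z_e)^2}{L_e}.$$

*Proof.* Put $\kappa=q_i-q_j$, $S=q_i+q_j$ and $\gamma=(1-\varepsilon)/8$. We may assume that $\kappa L_e>0$ and $q_j<\theta$. By (7), we may replace $\sigma t_e$ by $\beta\kappa L_e$. Write $z_e=x\kappa L_e$ and $y=x+\beta$. By (7),
$$0\le x\le\zeta,\qquad \kappa^2x(x-0.13)\le\sigma/7.14.\tag{9}$$

First suppose that $q_i\le\theta$, so that $\kappa\le1+\theta$. Then
$$\omega_j-\omega_i=\kappa(1+S/2),\qquad \omega_i+\omega_j=2\Theta-S-(S^2+\kappa^2)/4.$$
After division by $\kappa^2L_e$, the claim becomes
$$M+SV+\gamma S^2/\kappa^2+0.3\,(S^2+\kappa^2)y^2\ge0,\tag{10}$$
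where
$$M=\gamma+y-2\beta-2.4\,\Theta y^2,\qquad V=y/2-\beta+1.2\,y^2.$$
Both $M$ and the left side of (10) are concave in $x$. Completing the square in $S$, we see that (10) follows from
$$M\ge\kappa^2\big(V^2/(4\gamma)-0.3\,y^2\big).\tag{11}$$
Note that $\zeta=5/(16\theta)-1/4$.

*Case $\theta\le1/4$.* Here $\beta=0.083$, $\gamma=0.095$, $2.4\,\Theta\le0.675$ and $\sigma\le1/34$. We discard the term $0.3y^2$ in (11).

At $x=0$ we have $M>0.007$ and $\kappa^2V^2/(4\gamma)<0.005$. At $x=0.2$ we have $M>0.15$ and $\kappa^2V^2/(4\gamma)<0.1$. By concavity, (10) holds for $0\le x\le0.2$.

For $x\ge0.2$ we have $0\le V\le x(1.2x+0.7)$. By (9),
$$\kappa^2V^2/(4\gamma)\le1.06\,\sigma(1.2x+0.7)^2.$$
This bound is convex in $x$, so we need only compare it with $M$ at $x=0.2$ and $x=\zeta$. At $x=0.2$ it is less than $0.03$. At $x=\zeta$ it is at most $0.0015/\sigma+0.062$. There $2.4\,\Theta y=(1+\theta/2)(0.75-0.4008\,\theta)\le0.75$, so $M\ge0.0078/\sigma-0.071$, which is larger.

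*Case $\theta>1/4$.* Here $\beta=0.1001$, $\gamma=0.12$, $2.4\,\Theta\le1.815$ and $1/34<\sigma<0.09$.

At $x=0$ we have $M>0.0017$, and the right side of (11) is less than $0.0001$. At $x=0.13$ we have $M>0.05$, and the right side is negative. By concavity, (10) holds for $0\le x\le0.13$.

For $x\ge0.13$, the right side of (11) is at most $\kappa^2(V-0.379y)(V+0.379y)/0.48$, and
$$V-0.379\,y\le(x-0.13)(1.2x+0.52),\qquad 0\le V+0.379\,y\le x(1.2x+1.12).$$
By (9), the right side of (11) is therefore at most
$$0.292\,\sigma(1.2\zeta+0.52)(1.2\zeta+1.12)\le0.292\,(0.00141/\sigma+0.056+0.466\,\sigma)<0.035.$$
The last inequality follows by convexity from its values at $\sigma=1/34$ and $\sigma=0.09$. At $x=\zeta$,
$$M=-0.0802+\Big(\frac{0.3125}\theta-0.1499\Big)\big(0.25-0.01524\,\theta+0.17988\,\theta^2\big).$$
This decreases in $\theta$ and exceeds $0.036$ at $\theta=0.585$. By concavity, $M>0.035$ for $0.13\le x\le\zeta$.

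Finally suppose that $q_i>\theta$. Then $\omega_i=z_e=0$, and the claim is
$$\gamma(1+S^2/\kappa^2)\ge\beta\omega_j(1/\kappa+1.2\beta).$$
The right side is at most its value at $q_i=\theta$, which is $\beta\big(1+\frac{\theta+q_j}2\big)\big(1+1.2\beta(\theta-q_j)\big)$.

* If $q_j\ge0$, this is less than $2\gamma$, while $S\ge\kappa$.
* If $q_j\le-\theta$, it is at most $\beta(1+2.4\beta\theta)<\gamma$.
* If $-\theta<q_j<0$, the left side increases with $q_i$, so the claim follows from the case $q_i=\theta$, $x=0$. ∎

**Theorem 4.4.** *In any normed plane, every network satisfies*
$$L\ge\sqrt{A_6}\,\sum_i\min(a_i,1).$$
*Every tiling by tiles of area at most $1$ has perimeter ratio at least $\sqrt{A_6}$. Equality holds for the tiling by translates of the unit-area copy of $H$.*

*Remarks.* For the Euclidean norm $A_6=2\sqrt3$, and we recover Hales's bound $\sqrt[4]{12}$.

For normal tilings by unit-area tiles, the theorem says that the lower average perimeter is at least $2\sqrt{A_6}$. This answers the question of Lángi and Wang [LW], including the three regular polygons that they left open.

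We make no uniqueness claim. An irreducible Wulff shape other than a parallelogram has a whole circle of optimal hexagons.

*Proof of Theorem 4.4.* Normalize as in 2.3, suppose that some network has $L<2\sum\bar a_i$, and take the equilibrium of Proposition 3.3. Since $\mathcal E=\ell_0+\sum_{i\ge1}(\ell_i-G_i)$, inequality (6) gives
$$(1+\Theta)\mathcal E+1+p_0^2U\ \ge\ \sum_{i\ge0}Q_i,\tag{12}$$
where $Q_0=(1+\Theta-p_0)\ell_0$ and, for $i\ge1$,
$$Q=(1+\Theta)(\ell-G)+\tau^2-p\tau\ell+p^2\bar a-(1-\tau^2)R.$$
We show that $\sum Q_i\ge0$.

*Full faces.* The exterior has $Q_0=\omega_0\ell_0+\frac12q_0^2\ell_0$. A full face with $a\ge1$ has
$$Q=(\Theta-q-q^2/2)(\ell-2)+\tfrac12q^2\ell.$$
If $q>\theta$, both factors of the first term are nonpositive. A full face with $a<1$ has $Q=1+(1-\Theta)(2a-\ell)\ge\frac12q^2\ell$. Thus every bounded full face has
$$Q\ge\omega(\ell-2)+\tfrac12q^2\ell.$$
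We distribute the term $\frac12q^2\ell$ among the edges of the face, giving $\frac14q^2L_e$ to the edge $e$.

Now apply Lemma 4.2 to the faces with $q<\theta$ and add. Since $\hat\omega_j-\hat\omega_i\le\omega_j-\omega_i$ when $q_i\ge q_j$, Lemma 4.3 shows that each ordinary edge contributes a nonnegative amount. By Lemma 4.1 and $3\lambda\sigma=\theta^2$,
$$\sum_{\text{full}}Q_i\ \ge\ -\theta^2N_*+\sum_{e\text{ hot}}\big(\tfrac14q^2L_e-\lambda\sigma t_e\big),\tag{13}$$
where $q>\theta$ belongs to the full face at $e$. Since $\lambda\le10\theta/3$ and $\tau_e\ge3/4$, we have $\lambda\sigma t_e\le\frac12\theta(q-\theta)L_e$. So each hot edge contributes at least $\frac14(q-\theta)^2L_e$ to (13).

*Starved faces.* Here $\ell\ge G$. In each of the cases $\ell>2$, $\ell=2$ and $\ell<2$, Proposition 3.3(i) gives
$$(1+\theta)(\ell-G)+\tau^2-p\tau\ell+p^2a=(\theta+u)^2.$$
The concave edges of a starved face are hot. So by Lemma 2.4(c),
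$$R=6\sigma-\sum_e\big(\sigma\pm\Phi(I_e)\big)\le6\sigma+0.13\sum_{e\text{ hot}}\kappa_eL_e.$$
On a hot edge, $(1-\tau^2)\kappa_e=2u(q-\theta)$. Moreover $6\sigma(1-\tau^2)\le12\sigma u\le2\theta u$. If $u>0$, then $\ell\le2$, so $u^2\ge\frac14u^2\sum L_e$ in all cases. Therefore
$$Q\ \ge\ \theta^2+\sum_{e\text{ hot}}\big(\tfrac14u^2-0.26\,u(q-\theta)\big)L_e.\tag{14}$$

Add (14), over all starved faces, to (13). The terms $\theta^2$ cancel, and each hot edge is left with at least
$$\big(\tfrac14u^2-0.26\,u(q-\theta)+\tfrac14(q-\theta)^2\big)L_e\ge0.$$
Hence $\sum Q_i\ge0$. Since $\mathcal E<0$ and $p_0^2U=2p_0\eta U^2\le\eta U^2$, inequality (12) gives $\mathcal E+\eta U^2\ge-1$. This contradicts Proposition 3.3 and proves the inequality for networks.

Now consider a tiling by tiles of area at most $1$. For almost every $R$, the circle of radius $R$ and the part of the graph inside it form a network. Its bounded faces have area at most $1$ and fill the disc. So the length of the graph inside the disc is at least $\sqrt{A_6}\,\pi R^2-O(R)$, and by monotonicity this holds for all $R$. The hexagonal tiling attains the bound by 2.2. ∎

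## References

[B] P. Brass, Erdős distance problems in normed spaces, *Comput. Geom.* 6 (1996), 195–214.

[CN] A. Cesaroni and M. Novaga, Periodic partitions with minimal perimeter, arXiv:2212.11545.

[C] P. N. Chung, M. A. Fernandez, Y. Li, M. Mara, F. Morgan, I. Rosa Plata, N. Shah, L. Sordo Vieira and E. Wikner, Isoperimetric pentagonal tilings, arXiv:1111.6161.

[D] C. H. Dowker, On minimum circumscribed polygons, *Bull. Amer. Math. Soc.* 50 (1944), 120–122.

[F] L. Fejes Tóth, *Regular Figures*, Pergamon, 1964.

[H1] T. C. Hales, The honeycomb conjecture, *Discrete Comput. Geom.* 25 (2001), 1–22.

[H2] T. C. Hales, On the Reinhardt conjecture, arXiv:1103.4518.

[KRS] D. Kleinbock, A. Rao and S. Sathiamurthy, Critical loci of convex domains in the plane, arXiv:2003.13829.

[LW] Z. Lángi and S. Wang, The Honeycomb Conjecture in normed planes and an alpha-convex variant of a theorem of Dowker, arXiv:2406.10622.

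[Ma1] K. Mahler, On irreducible convex domains, *Proc. Kon. Ned. Akad. Wet.* 50 (1947), 98–107.

[Ma2] K. Mahler, On the minimum determinant and the circumscribed hexagons of a convex domain, *Proc. Kon. Ned. Akad. Wet.* 50 (1947), 692–703.

[M] F. Morgan, Soap bubbles in $\mathbf R^2$ and in surfaces, *Pacific J. Math.* 165 (1994), 347–361.

[MFG] F. Morgan, C. French and S. Greenleaf, Wulff clusters in $\mathbf R^2$, *J. Geom. Anal.* 8 (1998), 97–115.

[Mo] C. Moukarzel, Geometrical consequences of foam equilibrium, arXiv:cond-mat/9701006.

[R] K. Reinhardt, Über die dichteste gitterförmige Lagerung kongruenter Bereiche in der Ebene und eine besondere Art konvexer Kurven, *Abh. Math. Sem. Univ. Hamburg* 10 (1934), 216–230.

[T] P. P. Tammela, A bound on the critical determinant of a two-dimensional convex symmetric domain, *Izv. Vyssh. Uchebn. Zaved. Mat.* 12(103) (1970), 103–107.
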